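\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\title{On Fano indices of $\Q$-Fano $n$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{cl}[definition]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}[1]{\lceil #1\rceil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
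\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the largest Fano index of a $\Q$-Fano $n$-fold lies between
$2^{2^{n-3}}$ and $2^{2^{n+13}}$, and that every positive integer up to the
first number is a Fano index. Upper bounds of the same optimal order hold for the
index, the degree and the inverse of the $\alpha$-invariant of all $\eps$-lc
weak Fano varieties.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Fano varieties with terminal singularities are among the building blocks of
birational geometry. The index of a smooth Fano $n$-fold is at most $n+1$, but
on a singular one the canonical class can be far more divisible. In this paper
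we determine, in every dimension, how divisible it can be, up to a fixed power.
Varieties are defined over $\C$ unless stated otherwise, and $0<\eps\le 1$.

\begin{definition}
Let $X$ be a normal projective $n$-fold with $K_X$ $\Q$-Cartier.
\begin{enumerate}
\item[(1)] $X$ is Fano (resp.\ weak Fano) if $-K_X$ is ample (resp.\ nef and big).
\item[(2)] $X$ is $\eps$-lc if every prime divisor over $X$ has log discrepancy
at least $\eps$. Terminal and canonical singularities are $1$-lc.
\item[(3)] $X$ is a $\Q$-Fano $n$-fold if it is Fano, $\Q$-factorial and
terminal, and has Picard number one.
\end{enumerate}
\end{definition}

Besides the degree $(-K_X)^n$, we consider two invariants.

\begin{definition}
The Fano index and the $\alpha$-invariant of a klt weak Fano variety $X$ are
\begin{align*}
f(X)&:=\sup\{q\in\Q_{>0}\mid -K_X\sim_\Q qA\text{ for some integral Weil divisor }A\},\\
\alpha(X)&:=\inf\{\operatorname{lct}(X;D)\mid 0\le D\sim_\Q -K_X\}.
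\end{align*}
\end{definition}

Suzuki \cite{Su} uses integers $q$ and linear equivalence. Her index is at most
ours, and the two agree for all examples in this paper. She proved that the
index of a $\Q$-Fano 3-fold is at most $19$. Prokhorov \cite{Pr} showed that
$19$ occurs only for $\PP(3,4,5,7)$ and that $10$ does not occur. For canonical
Fano 3-folds, Jiang and Liu \cite{JL} obtained the sharp bound $66$. These proofs
rest on Reid's Riemann--Roch formula for 3-folds.

In higher dimensions all three invariants are bounded, by Birkar's theorem
\cite{Bi1,Bi2}, whose proof gives no explicit bounds. Birkar \cite{Bi3} also
bounded the degree of canonical Fano 4-folds explicitly. The dependence of the
degree on $\eps$ in a fixed dimension is treated by Bie, Du and Yu \cite{BDY},
and Jiao \cite{Ji} gives explicit discrepancy estimates for $\eps$-lc
modifications of $\PP^n$. Kasprzyk \cite{Kas} and Wang \cite{Wa} constructed
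terminal weighted projective spaces whose degree and index are doubly
exponential in $n$, and Wang conjectured that her examples have the largest
index. Sharp bounds in the canonical toric case are proved in
\cite{AKN,BKN,Li}. We show that the general case has the same order of growth.

\begin{thm}\label{main}
Let $X$ be an $\eps$-lc weak Fano variety of dimension $n$. Then:
\begin{enumerate}
\item[(1)] $f(X)\le(2/\eps)^{2^{n+13}}$. In particular, the Fano index of a
$\Q$-Fano $n$-fold is at most $2^{2^{n+13}}$.
\item[(2)] $(-K_X)^n$ and $1/\alpha(X)$ are at most $(2/\eps)^{2^{n+15}}$.
\item[(3)] If $n\ge3$, every positive integer $f\le 2^{2^{n-3}}$ is the Fano
index of a $\Q$-Fano $n$-fold. There is also a $\Q$-Fano $n$-fold for which
the degree and $1/\alpha$ exceed $2^{2^{n-3}}$.
\end{enumerate}
\end{thm}

Thus, for terminal as well as for canonical Fano $n$-folds, the maximum $M_n$ of
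the index, of the degree or of $1/\alpha$ satisfies
$\log_2\log_2M_n=n+O(1)$. In particular Wang's conjectural bounds hold up to a
power independent of $n$. We do not determine the exact maxima, and we have not
tried to optimize the constants $13$ and $15$.

Our model is the theory of lattice polytopes with one interior point, due to
Hensley \cite{He}, Lagarias and Ziegler \cite{LZ} and Pikhurko \cite{Pi}, and
in particular the product-sum inequalities used in \cite{AKN}. The proof has
two parts. In Section 2 we bound the singularities of a linear system
\emph{linearly} in its degree, with an explicit constant (Theorem~\ref{key}).
This is a quantitative relative of \cite[Theorem 1.8]{Bi2}. As in the toric
case we round a valuation by the box principle, but we do so directly in the
function field. In Section 3 we apply this estimate to the fibres of a tower of
fibrations of $X$. The tower comes from the differentiation method of
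\cite{EKL,HK} (see also \cite{AI,Ba}), and we use subadjunction on covering
families in the manner of \cite{Bi1}. Each added dimension at most squares the
degree, up to a factor which depends only on the dimension of the fibre. This
gives the exponent $2^{n+O(1)}$. We use neither complements nor the boundedness
of Fano varieties.

\section{Preliminaries}

In this section we collect what we need about counting sections, valuations,
fibrations and subadjunction. Our general references are \cite{KM,La}.

In a sub-pair $(Y,\Lambda)$, the $\Q$-divisor $\Lambda=\Lambda_+-\Lambda_-$ may
have a negative part. We write $a_\Lambda(E)$ for the log discrepancy of a prime
divisor $E$ over $Y$, and put $a_\Lambda(\rho\ord_E)=\rho\,a_\Lambda(E)$. The
sub-pair is $\eps$-lc if $a_\Lambda(E)\ge\eps$ for all $E$. For a nef and big
$\Q$-divisor $H$, let $\sigma(H)$ be its Seshadri constant at a very general
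point, and put
\[
T_H(E):=\sup\{\ord_ED\mid 0\le D\sim_\Q H\}.
\]
If $W\subset\PP^{h-1}$ is irreducible and nondegenerate of dimension $d$, then
general linear sections show that its degree and its Hilbert function $h_W$
satisfy
\begin{equation}\label{cast}
\deg W\ge h-d\ge\frac h{d+1},\qquad
h_W(m)\ge(h-d)\binom{m+d-1}{d}\ge\frac{h\,m^d}{(d+1)!}.
\end{equation}

Bend and break, applied to a general complete intersection curve, gives:

\begin{thm}[\cite{MM}]\label{bb}
If $H$ is a semiample and big $\Q$-divisor on a smooth projective $n$-fold $Y$
and $\sigma(H)\ge1$, then $K_Y\cdot H^{n-1}\ge-2nH^n$.
\end{thm}

\begin{lemma}\label{count}
Let $\psi\colon Y\to Z$ be a surjective morphism of smooth projective varieties
with connected fibres, $j=\dim Z\ge1$, and let $F$ be a general fibre. Let $D$
be an integral divisor with $D-K_Y\sim_\Q\psi^*Q+P+E$. Assume that $Q$ is nef
with $\sigma(Q)>2j$, that $P$ is nef and $\psi^*Q+P$ is big, and that $E\ge0$
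and $(Y,E)$ is klt near $F$. If $H^0(F,D|_F)\ne0$, then
$h^0(Y,D)\ge Q^j/(2j)^j$.
\end{lemma}

\begin{proof}
Let $r$ be the largest integer less than $Q^j/(2j)^j$. We choose very general
points $z_1,z_2,\dots\in Z$ one after another. For $0\le i\le r$ and $m$ large
and divisible, some members of $|mQ/2|$ have multiplicity at least $jm$ at
$z_1,\dots,z_i$. Let $D_i$ be $1/m$ times a general such member, and let
$\J_i=\J(Y,E+\psi^*D_i)$, where $m$ is chosen so that this multiplier ideal is
as large as possible. Then $\J_{i+1}\subset\J_i$, and $\J_{i+1}$ vanishes along
$F=\psi^{-1}(z_{i+1})$, while $\J_i$ is trivial near $F$.

On the blow-up of $F$, with exceptional divisor $E_F$, the divisor
$\psi^*Q/2+P-jE_F$ is nef and big. By Nadel vanishing,
$H^0(Y,\Oh(D)\otimes\J_i)\to H^0(F,D|_F)$ is surjective. Hence the $r+1$ spaces
$H^0(Y,\Oh(D)\otimes\J_i)$ are nonzero and strictly decreasing.
\end{proof}

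All valuations are trivial on $\C$. The next lemma says that a valuation which
is small on a large subring is small on the whole ring.

\begin{lemma}\label{width}
Let $U_m$ $(m\ge1)$ be $\C$-subspaces of a field such that
$U_mU_{m'}\subset U_{m+m'}$, $\dim U_1^m\ge c_1m^n$ and $\dim U_m\le c_2m^n$.
Let $w$ be a real valuation and $I$ an interval of length $\ell>0$ with
$w(U_1^m\setminus0)\subset mI$ for all $m$. Then for $0\ne s\in U_m$, the
distance $\delta$ from $w(s)/m$ to $I$ is at most $2^{n+1}\ell c_2/c_1$.
\end{lemma}

\begin{proof}
Assume $\delta>0$. Consider the subspaces $s^iU_1^{m(N-i)}$ of $U_{mN}$ for
$0\le i\le N/2$. If $i'-i>N\ell/\delta$, then the $i$-th and the $i'$-th have no
value of $w$ in common. For $N\gg0$ we can choose at least $\delta/2\ell$ such
indices, and the sum of the corresponding spaces is direct. Therefore
$(\delta/2\ell)\,c_1(mN/2)^n\le c_2(mN)^n$.
\end{proof}

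Let $K$ be a function field of dimension $n$. For a valuation $w$ of $K$, let
$\gr_wK$ be the associated graded ring and $\ini_w\phi$ the initial form of
$\phi\in K^*$. We call $z_1,\dots,z_n$ \emph{$w$-independent} if their initial
forms are algebraically independent over $\C$. Equivalently, the value of any
polynomial in the $z_i$ is the least value of its monomials. If this holds for
$w=\ord_E$, then $\dlog z:=\bigwedge_i dz_i/z_i$ has a simple pole along $E$.

\begin{lemma}\label{perturb}
Let $z_1,\dots,z_n$ be $w$-independent for a real valuation $w$. Let $w'$ be a
real valuation of the fraction field of $\gr_wK$ such that the $\ini_wz_i$ are
$w'$-independent. Let $U\subset K$ be a finite dimensional subspace. Then for
every small $\eta>0$ there is a real valuation $w_\eta$ of $K$ such that the
$z_i$ are $w_\eta$-independent and
$w_\eta(\phi)=w(\phi)+\eta\,w'(\ini_w\phi)$ for all $0\ne\phi\in U$.
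\end{lemma}

\begin{proof}
The lexicographic valuation $\nu=(w,w'\circ\ini_w)$ is Abhyankar, because the
$z_i$ are $\nu$-independent. Choose a basis of $U$ with linearly independent
$\nu$-initial forms. By local uniformization of Abhyankar valuations
\cite[Theorem 1.1]{KK}, $\nu$ dominates a regular local ring of $K$ whose
parameters $y_1,\dots,y_e$ have $\Q$-independent values, and in which the $z_i$
and the basis elements are units times Laurent monomials. Let $w_\eta$ be the
monomial valuation with the positive weights $w(y_i)+\eta w'(\ini_wy_i)$. For
both $\nu$ and $w_\eta$, the initial form of a unit $u$ times $y^a$ is
$\bar uy^a$. So linear and algebraic independence of these initial forms is
preserved. For small $\eta$, the order of the values of the basis elements is
preserved too.
\end{proof}

The following lemma is a variant of results in \cite{EKL,HK}.

\begin{lemma}\label{fib}
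Let $G$ be a geometrically integral projective variety of dimension $j\ge1$
over a field of characteristic zero, and $H$ an ample $\Q$-Cartier $\Q$-divisor.
There are $t\in\Q_{>0}$ and a dominant rational map $G\dashrightarrow Z$, with
$\dim Z\ge1$ and geometrically integral generic fibre, with the following
properties. Let $x$ be a geometric generic point of $G$, and $G'$ the closure of
the fibre through $x$. Then
\begin{enumerate}
\item[(1)] every nonzero section of $mH$ has multiplicity at most $2^{j+1}tm$
at $x$;
\item[(2)] for $m$ sufficiently divisible, the base locus of the sections of
$mH$ with multiplicity at least $tm$ along $G'$ coincides with $G'$ near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend scalars to the function field of $G$, and let $x$ be the tautological
point. Let $w$ be the supremum of $\mult_x(s)/m$ over the nonzero sections $s$
of all $mH$. For $0<t<w$, let $B_x(t)$ be the common zero set of the sections
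with $\mult_xs\ge tm$. Take a rational $w'\in(w/2,w)$, and an increasing chain
of irreducible components through $x$ of the sets $B_x(2^{i-j}w')$,
$0\le i\le j$. They have dimension less than $j$, so two consecutive ones
coincide. Thus for some $t>2^{-j-1}w$, the sets $B_x(t)$ and $B_x(2t)$ have a
common component $G_x$ through $x$. This gives (1).

If $\mult_xs\ge2tm$, the derivatives of $s$ of order at most $tm$ with respect
to the parameter $x$ have multiplicity at least $tm$ at $x$. Hence they vanish
on $G_x$. Since the $G_x$ cover $G$, it follows that $s$ has multiplicity at
least $tm$ along $G_x$ \cite[Proposition 2.3]{EKL}.

Let $y$ be a generic point of a geometric component $G'$ of $G_x$. We have just
shown that $G_y\subset B_y(t)\subset B_x(2t)$. All geometric components of $G_y$
are conjugate and so pass through $y$, and $B_x(2t)$ equals $G'$ near $y$.
Therefore $G_y=G'$. It follows that $G_x$ is geometrically integral, that
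$G_y=G_x$, and that (2) holds at $y$. The map $x\mapsto[G_x]$ to the Chow
variety is the required one.
\end{proof}

Finally we recall subadjunction. Let $(X,\Delta)$ be a projective pair with
$\Delta\ge0$. A subvariety $G$ is an \emph{exceptional lc centre} if
$(X,\Delta)$ is lc at the generic point of $G$ and has there exactly one lc place
$S$, whose centre is $G$. On a log resolution $g\colon X'\to X$ write
$g^*(K_X+\Delta)=K_{X'}+S+\Lambda'$, and put $\Lambda_S=\Lambda'|_S$. For a
normal birational model $F\to G$, the discriminant $B_F$ is defined by
\[
1-\mult_PB_F=\inf_T\frac{a_{\Lambda_S}(T)}{\ord_TP},
\]
where $T$ runs over the prime divisors over $S$ whose centre on $F$ is $P$.

\begin{thm}[{\cite{Kaw}, \cite[Theorem 0.2]{Am}, \cite[Section 8.6]{Ko}}]\label{subadj}
On every sufficiently high resolution $F$ of $G$, the $\Q$-divisor
$M_F=(K_X+\Delta)|_F-K_F-B_F$ is nef.
\end{thm}

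We also need a twisted form of Kawamata's proof that the discriminant is
effective.

\begin{lemma}\label{eff}
Let $P$ be a prime divisor on the normalization $F$ of $G$. Let $D$ be a
$\Q$-Cartier integral divisor on $X$ whose support does not contain $G$, and
put $d=\mult_P(D|_F)$. Then $\mult_PB_F\ge d-\lfloor d\rfloor$. In particular,
$B_F\ge0$.
\end{lemma}

\begin{proof}
Localize $X$ at the generic point of the image of $P$, and let $g$ resolve $D$
as well. By Kawamata--Viehweg vanishing, the restriction map
\[
\Oh_X(D)\supset g_*\Oh_{X'}(\up{g^*D-\Lambda'})\longrightarrow
g_*\Oh_S(\up{g^*D|_S-\Lambda_S})
\]
is surjective. Choose $h\in\C(G)$ with $\ord_Ph=-\lfloor d\rfloor-1$, vanishing
to high order at the other points of $F$ over the image of $P$. Suppose that the
inequality fails. Then $\ord_Ph+d>\mult_PB_F-1$. By the definition of $B_F$, all
coefficients of $\dv h+g^*D|_S-\Lambda_S$ exceed $-1$. So $h$ lifts to a section
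of $\Oh_X(D)$. This gives $\ord_Ph+d\ge0$, a contradiction.
\end{proof}

\section{Singularities of linear systems}

In this section we prove the estimate on which Theorem~\ref{main} depends. Let
$Y$ be a smooth projective variety of dimension $n\ge1$ with function field $K$,
and $H$ a semiample and big $\Q$-divisor with $\sigma(H)\ge1$. Put $V=H^n\ge1$
and $\deg D=(D\cdot H^{n-1})/V$.

\begin{thm}\label{key}
Let $(Y,\Lambda)$ be an $\eps$-lc sub-pair with $K_Y+\Lambda\sim_\Q-bH$, $b>0$.
Assume that $b+\deg\up{\Lambda_++\Lambda_-}\le7n$. Then for every prime divisor
$E$ over $Y$,
\[
T_H(E)\le(30n)^{25n^3}\eps^{-n-1}V\cdot a_\Lambda(E).
\]
\end{thm}

The proof occupies the rest of this section. Put $\gamma=(30n)^n$ and
$k_0=2n+1$. Define
\[
L_0=\big\lceil-\up{1/b}(K_Y+\Lambda)\big\rceil,\qquad L=L_0+\up{\Lambda_-},\qquad
R_k=H^0(Y,kL)\subset K.
\]
Then $L_0-H$ is $\Q$-linearly equivalent to an effective divisor,
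$\deg L\le15n$ and $\deg K_Y\le7n$.

Let $H'$ be $1/m$ times a general member of $|mH|$, with $m$ large and
divisible. Write $-(\Lambda+bH')=\dv\Omega$, where $\Omega$ is a formal root of
a rational pluricanonical form. The log discrepancy $a(E)=1+\ord_E\Omega$ of
$(Y,\Lambda+bH')$ satisfies
\begin{equation}\label{half}
\eps/2\le a_\Lambda(E)/2\le a(E)\le a_\Lambda(E),
\end{equation}
because $(Y,\Lambda+2bH')$ is lc. We also use formal roots of functions. We call
$\phi$ a \emph{$\Q$-section of degree $k$} if $\phi^m\in R_{mk}$ for some $m$.

\begin{cl}\label{dims}
Let $k\ge k_0$. Then $|kL|$ defines a generically finite map, and
\[
\gamma^{-1}k^nV\le\dim R_k\le\gamma k^nV,\qquad
h^0(K_Y+kL)\le\gamma k^nV,\qquad\vol(L)\le\gamma V.
\]
Moreover $|kL-\up{\Lambda_-}|$ and $|K_Y+kL-\up{\Lambda_-}|$ are not empty.
\end{cl}

\begin{proof}
Let $D$ be one of $kL$, $K_Y+kL$, $kL-\up{\Lambda_-}$ and
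$K_Y+kL-\up{\Lambda_-}$. As $-K_Y\sim_\Q bH+\Lambda$, the divisor $D-K_Y-kH$ is
$\Q$-linearly equivalent to an effective one. Lemma~\ref{count}, with $\psi$ the
identity, gives $h^0(D)\ge(k/2n)^nV$. Since $\sigma(kH)>n+1$, Nadel vanishing
shows that $|D|$ separates $1$-jets at a general point. By \eqref{cast} and the
Hodge index inequalities, $h^0(D)-n\le\vol(D)\le(\deg D)^nV\le(18nk)^nV$.
\end{proof}

By \eqref{cast} and Claim~\ref{dims}, every application of Lemma~\ref{width}
below has $c_2/c_1=(n+1)!\,\gamma^2$. The distance in that lemma is then at most
$\gamma^3\ell/3$.

We fix $E$, and first replace it by a divisor which computes a threshold.

\begin{cl}\label{place}
There are nonzero $s_1\in R_{k_0}$ and $s\in R_m$, a number $c\in\Q_{>0}$ and a
prime divisor $S$ over $Y$ with the following properties, where
$g=s^{1/m}/s_1^{1/k_0}$.
\begin{enumerate}
\item[(1)] $a(P)\ge c\ord_Pg$ for every prime divisor $P$ over $Y$, with
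equality exactly for $P=S$.
\item[(2)] $T_H(E)\le2\gamma^3a(E)/c$.
\end{enumerate}
\end{cl}

\begin{proof}
Let $s_1\in R_{k_0}$ have the least order along $E$. Apply Lemma~\ref{width} to
$U_m=R_{mk_0}$ and the interval from $\ord_Es_1$ to $k_0\sup\ord_E(s)/m$, the
supremum being over all $m$ and $0\ne s\in R_m$. Its length $\ell$ must satisfy
$k_0T_H(E)\le\gamma^3\ell$. So we can choose $s$ with
$\ord_Eg>T_H(E)/2\gamma^3$.

Take a log resolution with a simple normal crossing divisor $\sum E_i$ which
contains $E$ and supports $\dv\Omega$, $\dv s$, $\dv s_1$ and $L$. We may assume
that $L-\sum e_iE_i$ is ample for $(e_i)$ in a nonempty open set of positive
vectors. Let $G\sim_\Q L-\sum e_iE_i$ be general with small coefficients. For a
small $\delta>0$, change $s$ and $m$ so that $D=L+\frac1m\dv s$ is replaced by
$(1-\delta)D+\delta(G+\sum e_iE_i)$. The strict inequality for $\ord_Eg$
persists. For general rational $(e_i)$, the numbers $\ord_{E_i}(g)/a(E_i)$ are
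distinct. Let $1/c$ be the largest, attained by $S$.
\end{proof}

We may assume $c<1$. Put $v=\ord_S$ and $B_k=\gr_vR_k$. Then $B_k$ is a subspace
of $\gr_vK=\C(S)[\zeta,\zeta^{-1}]$ with $\dim B_k=\dim R_k$. Let $d(k)$ be the
transcendence degree of the field generated by the ratios of elements of $B_k$.

\begin{cl}\label{flat}
$d(k)=n$ for some $k$ with $k_0\le k\le\gamma^{4n+1}$.
\end{cl}

\begin{proof}
Put $k_1=2k_0$ and $e=\gamma^4$. Clearly $1\le d(k)\le d(ek)$ for $k\ge k_1$.
It suffices to derive a contradiction from $d(k)=d(ek)=j<n$ with $k\ge k_1$.

\textit{$1$. A degeneration.} Let $M$ be sufficiently divisible; in particular
$d(M)=n$. The valuation $\sum\phi_it^i\mapsto\min(v(\phi_i)+i)$ of $K(t)$ is given
by a divisor $X_0$ over $Y\times\A^1$ with function field $\C(S)(\zeta)$. The
restriction of $t^{-v(\phi)}\phi$ to $X_0$ is $\ini_v\phi$. Take a log
resolution $\mathcal Y\to Y\times\A^1$ containing $X_0$, on which the functions
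$t^{-v(\phi)}\phi$, $0\ne\phi\in R_M$, generate an invertible sheaf
$\Oh(M\HH)$. The $\Q$-divisor $\HH$ is nef and big over $\A^1$, and $\HH\le L$ on
the generic fibre. It does not contain $X_0$, and $\HH_0=\HH|_{X_0}$ is nef and
big.

By Kawamata--Viehweg vanishing, $H^0(K_{\mathcal Y}+X_0+\up{i\HH})$ surjects onto
$H^0(K_{X_0}+\up{i\HH_0})$. The former is a free $\C[t]$-module of rank at most
$h^0(K_Y+iL)$, and $t$ annihilates the latter. Hence
\begin{equation}\label{upper}
h^0(X_0,K_{X_0}+\up{i\HH_0})\le\gamma i^nV\qquad(i\ge k_0).
\end{equation}

\textit{$2$. The space $H^0(K_{X_0}+\up{k_1\HH_0})$ is not zero.} Take a nonzero
form $\omega\in H^0(K_Y+k_0L-\up{\Lambda_-})$. Then $\omega/\Omega$ is a
$\Q$-section of degree $k_0$. We have
\[
s_1\omega=\chi\cdot g^{-c}\Omega,\qquad\text{where}\quad
\chi=(\omega/\Omega)\,s^{c/m}s_1^{1-c/k_0}
\]
is a $\Q$-section of degree $k_1$. The number $\kappa=v(\chi)$ equals
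$1+\ord_S(s_1\omega)$, so it is an integer. Since $v(g)>0$, the number
$\kappa/k_1$ lies strictly between the least and the greatest value of $v/M$ on
$R_M$.

Consider the form $\tilde\omega=t^{-\kappa}s_1\omega\wedge dt/t$. For a prime
divisor $\Gamma\subset\mathcal Y$, the number
$1+\ord_\Gamma\tilde\omega+k_1\mult_\Gamma\HH$ is the sum of
\[
1+\ord_\Gamma(g^{-c}\Omega\wedge dt/t)\qquad\text{and}\qquad
\ord_\Gamma(t^{-\kappa}\chi)+k_1\mult_\Gamma\HH.
\]
Both terms are nonnegative. By Claim~\ref{place}, the first vanishes only if
$\Gamma$ is monomial with respect to $S$ and $t$, say with weights $(e_1,e_2)$.
In that case $\ord_\Gamma(t^{-v(\phi)}\phi)=(e_1-e_2)v(\phi)$ for $\phi\in K^*$.
So the second term is positive unless $e_1=e_2$, that is, unless $\Gamma=X_0$.
For $X_0$ both terms vanish. Thus $\tilde\omega$ is a section of
$K_{\mathcal Y}+X_0+\up{k_1\HH}$ with nonzero residue on $X_0$.

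\textit{$3$. Too many sections.} Fix $0\ne\phi\in B_k$. After replacing $X_0$ by
a higher log resolution, which changes none of the spaces above, $B_{ek}$
induces a morphism $\psi\colon X_0\to Z$ with connected fibres onto a smooth
$j$-fold. The spaces $B_k/\phi$ and $B_{ek}/\phi^e$ lie in $\C(Z)$. We may assume
that they generate invertible sheaves $\Oh_Z(N)$ and $\Oh_Z(eQ)$. Then $N$ is
free and big, $N\le Q$, and $\psi^*Q\le k\HH_0+\dv\phi$. In particular
$\sigma(Q)\ge1$. By \eqref{cast},
\[
Q^j\ge\frac{\dim B_{ek}}{n\,e^{j}}\ge\frac{e\,k^nV}{n\gamma}.
\]
By step 2, Lemma~\ref{count} applies to
$D=K_{X_0}+\up{k_1\HH_0+(2n+1)\psi^*Q}$, and gives $h^0(D)\ge Q^j$. On the other
hand, $h^0(D)\le\gamma(2n+2)^nk^nV$ by \eqref{upper}. Therefore
$e\le n(2n+2)^n\gamma^2\le\gamma^3$, a contradiction.
\end{proof}

Fix such a $k$ and $0\ne s_0\in R_k$. Put $U_m=R_{mk}/s_0^m$, $U=U_1$ and
$\delta=\eps\gamma^{-8}$. By Claim~\ref{flat}, $U$ contains $v$-independent
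elements $z_1,\dots,z_n$.

\begin{cl}\label{box}
There are $r\in\Q$ and a homomorphism $p\colon K^*\to\Z$ such that
\[
1\le r\,v(g)\le\gamma k^nV(\gamma^9/\eps)^n
\]
and $\theta:=rv-p$ satisfies $|\theta|\le\delta$ on $U\setminus0$.
\end{cl}

\begin{proof}
Refine $v$ to a valuation $\nu$ for which the $\nu(z_i)$ are $\Q$-independent.
Its value group $\mathbf G$ is isomorphic to $\Z^n$, and $v$ factors through it.
Choose $u_1,\dots,u_n\in U$ so that $I=|\det(\nu(u_i))|$ is maximal. Then every
element of $\nu(U\setminus0)$ has coordinates in $[-1,1]$ with respect to the
$\nu(u_i)$. Moreover
\[
I\le[K:\C(u_1,\dots,u_n)]\le\vol(kL)\le\gamma k^nV.
\]
Put $q=\up{n/\delta}\le\gamma^9/\eps$. In the coordinates given by the
$\nu(u_i)$, the torus $\Hom(\mathbf G,\R)/\Hom(\mathbf G,\Z)$ is a union of
$Iq^n$ cubes of side $1/q$. Two of the points $iv/v(g)$, $0\le i\le Iq^n$, lie
in the same cube. Let $rv$ be their difference.
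\end{proof}

The homomorphism $p$ need not be a valuation. We now show that it agrees with
one on $U$.

\begin{cl}\label{round}
Let finitely many nonzero $\phi_i\in U_{m_i}$ be given. For $\tau=0$ there is a
real valuation $w$ of $K$ such that
\begin{enumerate}
\item[(a)] $z_1,\dots,z_n$ are $w$-independent;
\item[(b)] $w=p+\tau\theta$ on $U\setminus0$;
\item[(c)] $|w(\phi_i)-rv(\phi_i)|\le(1-\tau)\gamma^3\delta m_i$ for all $i$.
\end{enumerate}
\end{cl}

\begin{proof}
Consider the set of $\tau\in[0,1]$ for which such a $w$ exists. It contains $1$,
with $w=rv$. It is closed. Indeed, by (a), (b) and its minimal polynomial over
$\C(z_1,\dots,z_n)$, each element of $K^*$ has bounded values, so we can take a
pointwise limit of valuations along an ultrafilter. It remains to show that any
$\tau>0$ in the set can be decreased. Let $w$ be a valuation for $\tau$.

Let $1=x_0,\dots,x_{h-1}$ be a basis of $U$ whose initial forms $\bar x_a$ are a
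basis of $\gr_wU$. They are the coordinates of a nondegenerate variety
$W\subset\PP^{h-1}$. We have $h_W(m)\le\dim U_m\le\gamma^2hm^n$, so $\dim W=n$ by
(a). The rational weights $\theta(x_a)$ determine an action of $\C^*$ on
$\PP^{h-1}$. We assert that it preserves $W$.

Put $\mu=\gamma^4$. Since $2\mu\delta<1$ and $\tau>0$, (b) shows that two
monomials of degree $\mu$ in the $x_a$ with the same value of $w$ have the same
value of $p$, and hence of $\theta$. The ideal of $W$ is homogeneous for the
weights $w(x_a)$. So its part of degree $\mu$ is $\C^*$-stable, and vanishes on
the closure $W'$ of $\C^*\cdot W$. If $W'\ne W$, then $\dim W'=n+1$, and
\eqref{cast} gives
\[
\frac{h\mu^{n+1}}{(n+2)!}\le h_{W'}(\mu)=h_W(\mu)\le\gamma^2h\mu^n.
\]
This contradicts $(n+2)!\le\gamma$, and proves the assertion.

Thus $\C[\bar x_1,\dots,\bar x_{h-1}]$ is graded by the weights $-\theta(x_a)$.
Let $w'$ be the valuation which takes the least weight, extended in any way to
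the fraction field of $\gr_wK$. Then $w'(\ini_w\phi)=-\theta(\phi)$ for
$0\ne\phi\in U$, and the $\ini_wz_i$ are $w'$-independent. On $(\gr_wU)^m$ we
have $|w'|\le m\delta$. By Lemma~\ref{width}, $|w'|\le\gamma^3\delta m$ on
$\gr_wU_m$. Now apply Lemma~\ref{perturb} to the span of $U$ and the $\phi_i$.
The valuation $w_\eta$ satisfies (a), (b) and (c) for $\tau-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Put $L'=kL+\dv s_0$, so that $U_m=H^0(mL')$. The form
$J=dz_1\wedge\dots\wedge dz_n$ is a section of $K_Y+(n+1)L'$. Take
$0\ne y\in H^0(L'-\up{\Lambda_-})\subset U$. Then
$\phi_1=(yJ/\Omega)^i$ lies in $U_{(n+2)i}$ for some $i\ge1$, and
\begin{equation}\label{jac}
\frac{\Omega}{\dlog z}=\frac{y\,z_1\cdots z_n}{\phi_1^{1/i}}.
\end{equation}
Let $w$ be the valuation of Claim~\ref{round} for $\phi_1$,
$\phi_2=s^k/s_0^m\in U_m$ and $\phi_3=s_1^k/s_0^{k_0}\in U_{k_0}$. Then
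$w(g)\ge rv(g)-2\gamma^3\delta>0$, so $w$ is not trivial. Its restriction to
$\C(z_1,\dots,z_n)$ is monomial with integer weights. Hence $w=\rho\ord_{E'}$
for a prime divisor $E'$ over $Y$ and some $\rho\in\Q_{>0}$.

Let $e$ be the denominator of $\rho$. The ring $\bigcup U_m$ has fraction field
$K$, so some $U_{m_0}$ contains $e$ elements whose values are distinct modulo
$\Z$. The products of their initial forms with $(\gr_wU)^m$ form a direct sum in
$\gr_wU_{m+m_0}$. Letting $m\to\infty$ we get $e\le(n+1)!\,\gamma^2\le\gamma^3$.
By \eqref{half}, $a(w)\ge\eps/2\gamma^3$.

The $z_i$ are independent for both $v$ and $w$. So $a(v)$ and $a(w)$ are the
values of \eqref{jac}, and
\[
|a(w)-r\,a(v)|\le(n+1)\delta+(n+2)\gamma^3\delta\le\eps\gamma^{-4}.
\]
It follows that
\[
\eps\gamma^{-4}\le r\,a(v)=c\,r\,v(g)\le c\,\gamma^{9n+1}k^n\eps^{-n}V.
\]
Since $k\le\gamma^{4n+1}$, Claim~\ref{place}~(2) gives
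$T_H(E)\le2\gamma^{4n^2+10n+8}\eps^{-n-1}Va(E)$. This proves the theorem.
\end{proof}

\section{Fano indices of $\Q$-Fano $n$-folds}

In this section we prove Theorem~\ref{main}. Passing to the anticanonical model
preserves the $\eps$-lc property, the degree and $\alpha$, and does not decrease
$f$. So from now on $X$ is an $\eps$-lc Fano variety of dimension $n$. Choose
$b\in\Q_{>0}$ so that $H=-K_X/b$ satisfies $1\le\sigma(H)\le2$. By
Theorem~\ref{bb}, $b\le2n$.

Apply Lemma~\ref{fib} to $X$, then to the generic fibre of the resulting map,
and so on. We obtain numbers $t_0,\dots,t_{r-1}$ and rational maps
$\varphi_l\colon X\dashrightarrow Z_l$ to smooth projective varieties. The
closures of their fibres through a very general point $x$ form a chain
\[
X=G_0\supsetneq G_1\supsetneq\dots\supsetneq G_r=\{x\},
\]
and $(G_k,G_{k+1},t_k)$ satisfies (1) and (2) of Lemma~\ref{fib} at $x$. Fix a
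log resolution $\pi\colon Y\to X$ on which all $\varphi_l$ are morphisms. Let
$F_l\subset Y$ be the fibre over $G_l$, which is a resolution of $G_l$.

The argument compares the following quantities.

\begin{definition}
Put $j_l=\dim G_l$ and
\[
V_l=H^{j_l}\cdot G_l,\qquad\beta_l=\sum_{k<l}\frac{2j_k}{t_k},\qquad
N_l=(30j_l)^{25j_l^3}\eps^{-j_l-1}V_l\quad(l<r).
\]
We call the level $l$ \emph{good} if $l<r$ and $2\beta_lN_l<1$.
\end{definition}

The level $0$ is good. We have $V_r=1$, and $V_l\ge1$ because $\sigma(H)\ge1$.

\begin{lemma}\label{tower}
$\beta_r\ge1$, and $V_k\le(4^{j_k+1}t_k)^{j_k-j_l}\,V_l$ for $k<l$.
\end{lemma}

\begin{proof}
A curve $C$ through $x$ lies in $G_k$ but not in $G_{k+1}$ for some $k$. Then
$H\cdot C\ge t_k\mult_xC$ by Lemma~\ref{fib}~(2). So
$\min t_k\le\sigma(H)\le2$, and $\beta_r\ge1$.

Put $d=j_k-j_l$. Filter the sections of $mH$ on $G_k$ by their order along
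$F_l\subset F_k$. This order is at most $2^{j_k+1}t_km$, and the normal bundle of
$F_l$ is trivial. Letting $m\to\infty$ we get
$V_k\le\binom{j_k}{d}(2^{j_k+1}t_k)^dV_l$.
\end{proof}

The number $\beta_l$ is the cost of making $G_l$ an lc centre. The proof uses
the method of Angehrn and Siu \cite{AS}.

\begin{lemma}\label{centre}
Let $0<l<r$. Let $\Delta'\sim_\Q\beta'H$ be effective and klt at the generic
point $\xi$ of $G_l$. For every rational $\beta>\beta'+\beta_l$ there is
$\Delta\sim_\Q\beta H$ such that $\Delta\ge\Delta'$ and $G_l$ is an exceptional
lc centre of $(X,\Delta)$.
\end{lemma}

\begin{proof}
Put $\Delta_0=(1+\eta)\Delta'$ with $\eta>0$ small. For $1\le k\le l$ we
construct $\Delta_k$, lc at $\xi$, with an lc centre $W$ such that
$G_l\subset W\subset G_k$.

Suppose that $\Delta_k$ is given, $0\le k<l$. Let $m$ be large and divisible and
$\mu=t_km$. Consider the sections of $mH$ on $X$ whose restriction to $G_k$ is
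zero or has multiplicity at least $\mu$ along $G_{k+1}$. Their base locus is
$G_{k+1}$ near $\xi$. Let $D\sim_\Q H$ be $1/m$ times the average of many general
members. We assert that $(1-\delta)\Delta_k+(2j_k/t_k)D$ is not klt at $\xi$ for
small $\delta>0$.

For $k=0$ this is clear, as $(2n/t_0)D$ has multiplicity at least $2n$. Let
$k>0$, and put $\mathfrak a_y=I_{G_k}+\mathfrak m_y^\mu$ for $y\in W$. On a log
resolution, let $S$ be an lc place with centre $W$. For general $y$, take the
monomial valuation with weight $\mu$ on $S$ and weight $1$ on local coordinates of
$W$ at $y$. Its log discrepancy for $\Delta_k$ is $\dim W\le j_k$, and its value
on $\mathfrak a_y$ is at least $\mu$. So
$(X,(1-\delta)\Delta_k,\mathfrak a_y^{2j_k/\mu})$ is not klt at $y$, for small
$\delta$ independent of $y$. By semicontinuity of log canonical thresholds, this
remains true when $y$ is a general point of $G_l$. Our sections lie in
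$\mathfrak a_y$ for such $y$, so the assertion follows.

Let $\Delta_{k+1}=(1-\delta)\Delta_k+cD$, where $c\le2j_k/t_k$ is the threshold
at $\xi$. By Bertini's theorem its lc centres through $\xi$ lie in $G_{k+1}$. In
the end $G_l$ is an lc centre of $\Delta_l$. We make it exceptional by an
arbitrarily small tie-breaking \cite[Proposition 8.7.1]{Ko}, and add a general
effective multiple of $H$. If all perturbations are small compared with $\eta$,
the result is at least $\Delta'$.
\end{proof}

\begin{prop}\label{isol}
Let $0<l<r$, and let $G_l$ be an exceptional lc centre of $(X,\Delta)$, where
$0\le\Delta\sim_\Q\beta H$ and $\beta N_l<1$. Then $G_l$ is a connected component
of the non-klt locus $\Nklt(X,\Delta)$.
\end{prop}

\begin{proof}
Put $F=F_l$, $j=j_l$ and $\Lambda=(\pi^*K_X-K_Y)|_F$. Then $(F,\Lambda)$ is an
$\eps$-lc sub-pair, $K_F+\Lambda\sim_\Q-bH$ and $\sigma(H|_F)\ge1$. For a
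resolution $F'\to F$, let $\Lambda_{F'}$ be the crepant pullback of $\Lambda$,
and put $\Delta_{F'}=B_{F'}-\Lambda_{F'}$. Then
\[
\Delta_{F'}+M_{F'}\sim_\Q\beta H.
\]
The divisor $\Delta_F$ is the discriminant of $(Y,\pi^*\Delta)$ on $F$, so
$\Delta_F\ge0$ by Lemma~\ref{eff}. For $F'$ sufficiently high, $M_{F'}$ is nef
by Theorem~\ref{subadj}, and $\Delta_{F'}\ge0$ by the negativity lemma.

We check the remaining hypothesis of Theorem~\ref{key} for $(F,\Lambda)$. We have
$\deg\Delta_F\le\beta<1$, and $\deg B_F\le\beta-b+2j$ by Theorem~\ref{bb}.
Divisors contracted by $F\to G_l$ have degree $0$. Let $P$ be any other prime
divisor on $F$. Then $\mult_PB_F\ge0$ by Lemma~\ref{eff}, so
$\mult_P\Lambda_-\le\mult_P\Delta_F$. If $\mult_P\Lambda\notin\Z$, the same
lemma, applied to a suitable multiple of $K_X$, gives $\mult_PB_F\ge1/2$. Hence
\[
b+\deg\up{\Lambda_++\Lambda_-}\le b+\deg\Delta_F+2\deg B_F\le4j+3\le7j.
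\]
Now Theorem~\ref{key} shows that every prime divisor $P\subset F'$ satisfies
\[
\mult_P\Delta_{F'}\le\beta\,T_{H|_F}(P)\le\beta N_l\,a_\Lambda(P)<a_\Lambda(P),
\]
that is, $\mult_PB_{F'}<1$. This holds on all sufficiently high $F'$. So, in the
notation of Section 1, all coefficients of $\Lambda_S$ are less than $1$. Thus $S$
meets no component of $\Lambda'$ of coefficient at least $1$. We conclude by the
connectedness theorem \cite[Theorem 5.48]{KM}.
\end{proof}

\begin{cor}\label{good}
Let $l$ be a good level.
\begin{enumerate}
\item[(1)] If $D\sim_\Q\tau H$ is a prime divisor on $X$, then $1/\tau\le2N_l$.
\item[(2)] If $l>0$, then $2\beta_l\ge b$.
\item[(3)] $G_l$ is an $\eps$-lc Fano variety, and $K_{G_l}=K_X|_{G_l}$.
\end{enumerate}
Moreover, $1/\alpha(X)\le bN_0$.
\end{cor}

\begin{proof}
Theorem~\ref{key} applies to $(Y,\pi^*K_X-K_Y)$, since exceptional divisors have
degree $0$ and $b\le2n$. This gives the last assertion, and (1) for $l=0$. Let
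$l>0$. Lemma~\ref{centre} and Proposition~\ref{isol} show the following.
\begin{itemize}
\item[$(*)$] If $0\le\Delta'\sim_\Q\beta'H$ is klt at the generic point of $G_l$
and $2\beta'N_l\le1$, then every irreducible subvariety of $\Nklt(X,\Delta')$
which meets $G_l$ lies in $G_l$.
\end{itemize}

(1) We may assume $G_l\not\subset D$. The ample divisor $D$ meets $G_l$ and does
not lie in it. Apply $(*)$ to $\Delta'=D$.

(2) Suppose $2\beta_l<b$. Take $\Delta'\sim_\Q\beta'H$, with $\beta'$ slightly
larger than $\beta_l$, having one fibre as an lc centre. Then take a second very
general fibre outside the support of $\Delta'$. We obtain $\Delta\ge\Delta'$
such that $-(K_X+\Delta)$ is ample and the second fibre is a connected component
of $\Nklt(X,\Delta)$. But this locus is connected by Nadel vanishing, and it
contains the first fibre.

(3) It suffices to show that $\varphi_l$ is a morphism near $G_l$. If it is not
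defined at $y\in G_l$, then the image of $\pi^{-1}(y)$ in $Z_l$ contains a curve
through the point corresponding to $G_l$. A very general point of this curve is
very general in $Z_l$, and its fibre $G'$ contains $y$. Take $\Delta'$ as in (2),
with $G_l$ as an exceptional lc centre. Then $G_l$ is an irreducible component of
$\Nklt(X,\Delta')$, so $\Delta'$ is klt at the generic point of $G'$. This
contradicts $(*)$ for $G'$.
\end{proof}

What remains of the estimate is arithmetic. Logarithms are to the base $2$. Put
\[
\lambda=\log(2/\eps)\ge1,\qquad u_l=\frac{\log V_l}{2^{j_l}\lambda},\qquad
p(j)=25j^3\log(30j)+j+2\quad(j\ge1).
\]
Then $\log(2N_l)\le\log V_l+p(j_l)\lambda$ and $p(j)\le800\cdot2^j$. From
$\sum j^32^{-j}=26$, $\sum j^42^{-j}=150$ and the concavity of the logarithm, we
get
\begin{equation}\label{sum}
\sum_{j\ge0}\frac{3j+7}{2^j}+\frac12\sum_{j\ge1}\frac{p(j)}{2^j}
\le20+325\log\frac{30\cdot150}{26}+2<2500.
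\end{equation}

\begin{lemma}\label{step}
Let $l>0$, and suppose $\log(1/\beta_l)\le\log V_l+c\lambda$ with $c\ge0$. Then
there is $k<l$ such that $u_k\le u_l+2^{-j_l}(3j_l+7+c/2)$.
\end{lemma}

\begin{proof}
Since $\sum_{k<l}j_k^{-2}<2$, there is $k<l$ with $t_k\le4j_k^3/\beta_l$. Put
$j=j_l$ and $d=j_k-j$. By Lemma~\ref{tower} and $4^{i+2}i^3\le2^{6i}$,
\[
\log V_k\le(d+1)\log V_l+d(6j+6d+c\lambda).
\]
Divide by $2^{j+d}\lambda$, and use $d+1\le2^d$, $2d\le2^d$ and
$6d^2\le7\cdot2^d$.
\end{proof}

\begin{cor}\label{first}
There is a good level $l$ with $u_l\le2500$ and
$\log(2N_l)\le3300\cdot2^{j_l}\lambda$.
\end{cor}

\begin{proof}
Start at the level $r$, where $u_r=0$ and Lemma~\ref{step} applies with $c=0$.
At a level $l<r$ which is not good, it applies with $c=p(j_l)$. The dimensions
increase strictly, so we reach a good level. Now use \eqref{sum}.
\end{proof}

To bound the index, we apply all this to the graded ring of $(X,A)$. The next
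proposition contains Theorem~\ref{main}~(1).

\begin{prop}\label{cone}
Let $-K_X\sim_\Q qA$, where $A$ is an integral Weil divisor and $q\ge1$. Then
\[
q\le(2/\eps)^{2^{n+13}}\qquad\text{and}\qquad
(A^n)^{1/n}\ge(\eps/2)^{13200\cdot2^n}.
\]
\end{prop}

\begin{proof}
Let $R=\bigoplus_{m\ge0}H^0(X,mA)$, and let $\hat X=\Proj R[y]$, $\deg y=1$, be the
projective cone. Blowing up the vertex according to the grading gives
$\psi\colon\tilde X\to X$, a $\PP^1$-bundle over the smooth locus of $X$. It has
disjoint sections $X_0$ and $X_\infty$, of which $X_0$ is contracted, and
\[
X_\infty\sim X_0+\psi^*A,\qquad K_{\tilde X}+X_0+X_\infty=\psi^*K_X.
\]
Hence $K_{\tilde X}+(1-q)X_0\sim_\Q-(q+1)X_\infty$. So
$-K_{\hat X}\sim_\Q(q+1)X_\infty$ is ample, and $X_0$ has log discrepancy
$q\ge1$. The pair $(\tilde X,X_0+X_\infty)$ is crepant birational to the product
of $(Y,\pi^*K_X-K_Y)$ and $(\PP^1,0+\infty)$. So all divisors other than $X_0$ and
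$X_\infty$ have log discrepancy at least $\eps$ for this pair. Therefore
$\hat X$ is an $\eps$-lc Fano variety of dimension $n+1$.

Write $-K_{\hat X}=\hat b\hat H$ with $1\le\sigma(\hat H)\le2$, and
$X_\infty\sim_\Q\tau\hat H$. Corollaries~\ref{good}~(1) and \ref{first}, applied to
$\hat X$, give $\log(1/\tau)\le6600\cdot2^n\lambda$. Finally
$q+1=\hat b/\tau\le2(n+1)/\tau$ and $A^n=X_\infty^{n+1}\ge\tau^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~$(2)$]
Let $l$ be the level of Corollary~\ref{first}, and $j=j_l$. By
Corollary~\ref{good}~(3), we can apply Proposition~\ref{cone} to $G_l$ with
$A=-K_{G_l}$. Since $(-K_{G_l})^j=b^jV_l$, we obtain
\[
\log(1/b)\le(13200+2500)\,2^j\lambda.
\]
At any level $k$ with $0<k\le l$, we have $1/\beta_k\le\max(2N_k,2/b)$ by
Corollary~\ref{good}~(2). So Lemma~\ref{step} applies there with
$c=p(j_k)+15700\cdot2^j$. Continue the chain of levels in the proof of
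Corollary~\ref{first} until it reaches the level $0$. By \eqref{sum},
\[
u_0\le2500+7850\cdot2^j\sum_{i\ge j}2^{-i}=18200.
\]
Now $(-K_X)^n=b^nV_0$, $1/\alpha(X)\le bN_0$ and $b\le2n$. The logarithms of both
numbers are therefore less than $20000\cdot2^n\lambda<2^{n+15}\lambda$.
\end{proof}

It remains to construct the examples. They are modifications of those in
\cite{Kas,Wa}. Let $s_0,s_1,\dots=2,3,7,43,\dots$ be Sylvester's sequence, and put
$y_k=s_k-1=s_0\cdots s_{k-1}$. Then $\sum_{i<k}1/s_i=1-1/y_k$ and
$y_{k+1}=y_k(y_k+1)$. In particular $y_k\ge2^{2^{k-1}}$ for $k\ge1$.

\begin{prop}\label{ex}
Let $y=y_k$, $1\le m\le y+1$ and $1\le e_1,\dots,e_c\le y$. Then
\[
\PP\Big(1,\;m-1,\;\frac{my}{s_0},\dots,\frac{my}{s_{k-1}},\;1,\;e_1,\dots,e_c\Big),
\]
with the weight $m-1$ omitted if $m=1$, is a $\Q$-Fano variety of Fano index
$my+1+\sum e_i$.
\end{prop}

\begin{proof}
The space is well formed, so its index is the sum of the weights. We only have to
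check that it is terminal. Let $w$ be a weight and
$\theta\in\frac1w\Z\setminus\Z$. By the Reid--Tai criterion
\cite[Theorem 4.11]{Re}, we need $\sum\{w'\theta\}>1$, where $w'$ runs over all
weights and braces denote the fractional part. The second weight $1$ contributes a
positive amount. So, with $\phi=\{m\theta\}$, it suffices to show
\[
\Sigma:=\{\theta\}+\{(m-1)\theta\}+\sum_{i<k}\{y\phi/s_i\}\ge1.
\]
If $w=my/s_i$, then $\Sigma\equiv my\theta\equiv0$ modulo $\Z$, and $\Sigma>0$.
Otherwise $w\le y$. If $\phi=0$, the first two terms add up to $1$. If $\phi>0$,
they add up to at least $\phi$, and $x=y\phi\ge1$. Then
$\Sigma\ge x-\sum\lfloor x/s_i\rfloor\ge1$, because
$\sum\lfloor x/s_i\rfloor\le\lfloor x\rfloor\sum1/s_i<\lfloor x\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~$(3)$]
In Proposition~\ref{ex}, choose $c\ge1$ so that the dimension is $n$. Put
$e_2=\dots=e_c=1$, and let $e_1$ vary. We obtain all indices in the following
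ranges.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|}
\hline
X & f\\
\hline\hline
\text{smooth hypersurfaces in }\PP^{n+1} & 1\le f\le n\\
\hline
m=1,\ \ 0\le k\le n-2 & y_k\le f-n+k\le2y_k-1\\
\hline
2\le m\le y_k+1,\ \ 0\le k\le n-3 & 2y_k-1\le f-n+k\le y_{k+1}+y_k-2\\
\hline
\end{array}
\]
These ranges cover every integer from $1$ to $2y_{n-2}+1>2^{2^{n-3}}$. For
$y=y_{n-2}$, the $\Q$-Fano $n$-fold $\PP(1,1,1,y/s_0,\dots,y/s_{n-3})$ has degree
$(y+2)^n/y^{n-3}>y$ and $\alpha\le1/(y+2)$.
\end{proof}

We close with three questions which our method leaves open.

\par\vskip4pt
{\em Question $1$.} Let $f_n$ be the largest Fano index of a $\Q$-Fano $n$-fold.
Does $2^{-n}\log f_n$ converge, and is the limit the same for canonical Fano
varieties?

\par\vskip4pt
{\em Question $2$.} For large $n$, is the graded ring of a variety of largest index
a polynomial ring over a ring of bounded dimension?

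\par\vskip4pt
{\em Question $3$.} Is $f_4=881$, as Wang \cite{Wa} predicts?

\begin{thebibliography}{AKN}

\bibitem[Am]{Am} F. Ambro, \emph{Shokurov's boundary property}, J. Differential
Geom. 67 (2004), 229--255.

\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles},
arXiv:1901.09341.

\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point
separation for adjoint bundles}, Invent. Math. 122 (1995), 291--308.

\bibitem[AKN]{AKN} G. Averkov, J. Kr\"umpelmann and B. Nill, \emph{Largest integral
simplices with one interior integral point: solution of Hensley's conjecture and
related results}, Adv. Math. 274 (2015), 118--166.

\bibitem[Ba]{Ba} F. Balla\"y, \emph{Lower bounds for Seshadri constants via
successive minima of line bundles}, arXiv:2203.07149.

\bibitem[BKN]{BKN} G. Balletti, A. M. Kasprzyk and B. Nill, \emph{On the maximum dual
volume of a canonical Fano polytope}, arXiv:1611.02455.

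\bibitem[BDY]{BDY} P. Bie, P. Du and Z. Yu, \emph{Sharp polynomial upper bounds for
anticanonical volumes}, arXiv:2610.10537.

\bibitem[Bi1]{Bi1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties},
Ann. of Math. 190 (2019), 345--463.

\bibitem[Bi2]{Bi2} C. Birkar, \emph{Singularities of linear systems and boundedness
of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem[Bi3]{Bi3} C. Birkar, \emph{Anticanonical volume of Fano 4-folds},
arXiv:2205.05288.

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of
ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem[He]{He} D. Hensley, \emph{Lattice vertex polytopes with interior lattice
points}, Pacific J. Math. 105 (1983), 183--191.

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations},
Math. Ann. 325 (2003), 287--297.

\bibitem[JL]{JL} C. Jiang and H. Liu, \emph{A canonical Fano threefold has Fano index
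$\le66$}, preprint, 2025.

\bibitem[Ji]{Ji} J. Jiao, \emph{Boundedness of minimal modifications},
arXiv:2610.05638.

\bibitem[Kas]{Kas} A. M. Kasprzyk, \emph{Classifying terminal weighted projective
space}, arXiv:1304.3029.

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Subadjunction of log canonical divisors, II},
Amer. J. Math. 120 (1998), 893--899.

\bibitem[KK]{KK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local
uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005),
833--846.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and
adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.

\bibitem[LZ]{LZ} J. C. Lagarias and G. M. Ziegler, \emph{Bounds for lattice polytopes
containing a fixed number of interior points in a sublattice}, Canad. J. Math. 43
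(1991), 1022--1035.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II},
Springer, 2004.

\bibitem[Li]{Li} H. Liu, \emph{On Fano indices of weighted projective spaces},
arXiv:2608.03434.

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. 124 (1986), 65--69.

\bibitem[Pi]{Pi} O. Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika
48 (2001), 15--24.

\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{$\Q$-Fano threefolds of large Fano index, I},
Doc. Math. 15 (2010), 843--872.

\bibitem[Re]{Re} M. Reid, \emph{Young person's guide to canonical singularities},
Proc. Sympos. Pure Math. 46 (1987), 345--414.

\bibitem[Su]{Su} K. Suzuki, \emph{On Fano indices of $\Q$-Fano 3-folds}, Manuscripta
Math. 114 (2004), 229--246.

\bibitem[Wa]{Wa} C. Wang, \emph{Fano varieties with conjecturally largest Fano index},
arXiv:2308.06563.

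\end{thebibliography}

\end{document}
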